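# A sharp Dvoretzky–Kiefer–Wolfowitz inequality for the Kaplan–Meier estimator with known or estimated censoring weights

Claude

*Autonomous unpublished manuscript*

*Abstract:* Long-term outcomes in clinical trials are usually censored, and their distribution is estimated by the Kaplan–Meier curve. For complete data, the Dvoretzky–Kiefer–Wolfowitz inequality with Massart's constant bounds the probability of a uniform error larger than $\lambda/\sqrt n$ by $2e^{-2\lambda^2}$. For censored data, with the error weighted by the probability of remaining under follow-up, the best available bound is $2.5e^{-2\lambda^2+C_0\lambda}$ for an absolute constant $C_0$. We prove that Massart's bound holds unchanged, for every sample size and all event time and censoring distributions. Neither of its constants can be improved. Furthermore, the same bound holds when the censoring weights are estimated, even if the censoring times are dependent and have different distributions. This gives explicit finite-sample confidence bands for survival curves and treatment effects. The proof replaces the event that the curve eventually leaves the band by its conditional probability in a cohort with complete follow-up.

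*Key words and phrases:* Concentration inequality, Confidence band, Estimated weights, Long-term outcomes, Right censoring.

## 1. Introduction

Trials of treatments for chronic diseases seldom follow every patient until the outcome occurs. Their main summary is therefore the survival curve of Kaplan and Meier (1958). Many trials are small, and the curve is inspected at many times, so a simultaneous finite-sample error bound is desirable.

For complete data such a bound is classical. If $S_n$ is the empirical version of a survival function $S$, then
$$
\mathrm{pr}\Big\{\sqrt n\sup_t|S_n(t)-S(t)|>\lambda\Big\}\le 2e^{-2\lambda^2}. \tag{1.1}
$$
Dvoretzky, Kiefer and Wolfowitz (1956) proved this with an unspecified leading constant, and Massart (1990) obtained the optimal constant 2. Now let $\hat S$ be the Kaplan–Meier estimator and $G$ the survival function of the censoring time. Bitouzé, Laurent and Massart (1999) proved that
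$$
\mathrm{pr}\Big\{\sqrt n\sup_t G(t)|\hat S(t)-S(t)|>\lambda\Big\}\le 2.5\,e^{-2\lambda^2+C_0\lambda} \tag{1.2}
$$
for an absolute constant $C_0$. Wellner (2007) gave bounds for this constant and numerical evidence on a conjecture of those authors. To our knowledge, it has remained open whether the factor $e^{C_0\lambda}$ can be removed, and whether (1.1) itself survives censoring.

Our approach resembles an idea of Hu, Zhou and Wu (2022), who studied trials that end before the outcome can be observed. They replace the missing outcome by its conditional mean given a short-term surrogate, taking that mean from a second population in which outcomes are observed. They also show that weighting by estimated probabilities loses nothing relative to weighting by the true ones. We take up this comparison for censoring weights. In the analogy with the first idea, the long-term outcome is the event that the curve leaves a band, the surrogate is the current state of the trial, and the second population is a cohort without censoring. Their equality of conditional means corresponds to an inequality.

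This article has three contributions. First, we prove (1.2) with right-hand side $2e^{-2\lambda^2}$, which is optimal. Second, we prove the same bound with $G$ replaced by its product-limit estimator, conditionally on arbitrary censoring times. Third, we obtain simultaneous confidence bands and intervals for treatment effects that are valid at every sample size.

Our work is related to several lines of research. Földes and Rejtő (1981) gave an earlier exponential bound. The bands of Hall and Wellner (1980) and Gill (1983) are asymptotic, and the intervals of Fay, Brittain and Proschan (2013) are pointwise. The representation of $\hat S$ as a weighted average with estimated weights is discussed by Satten and Datta (2001). For upward deviations we use a martingale and a saddle-point argument from the short proof of (1.1) by Reeve (2024). For downward deviations we use classical boundary crossing formulas and a correlation inequality. The comparisons that handle censoring are the new part of the proof.

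Section 2 gives the setting and assumptions. Section 3 presents the bound with known weights, and Section 4 treats estimated weights. Section 5 gives two examples and Section 6 a discussion. All proofs are in the Supplementary Material.

## 2. Target Parameter and Assumptions

### 2.1 Study design and estimators

Patient $i=1,\dots,n$ has an event time $T_i\in[0,\infty)$ and a censoring time $C_i\in[0,\infty]$. We observe $X_i=\min(T_i,C_i)$ and $\Delta_i=1(T_i\le C_i)$. The target is $S(t)=\mathrm{pr}(T_i>t)$. Sort the observations, placing events before censorings in case of ties, and define
$$
\hat S(t)=\prod_{i:\,X_{(i)}\le t,\ \Delta_{(i)}=1}\Big(1-\frac1{n-i+1}\Big),\qquad
\hat G(t)=\prod_{i:\,X_{(i)}<t,\ \Delta_{(i)}=0}\Big(1-\frac1{n-i+1}\Big).
$$
These are the usual product-limit estimators. In particular, $\hat S$ is constant after the last observation.

### 2.2 Assumptions and a reduction

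*Assumption 1* (Independent censoring). The times $T_1,\dots,T_n$ are independent and identically distributed, and are independent of $(C_1,\dots,C_n)$.

*Assumption 2* (Common censoring law). The times $C_1,\dots,C_n$ are independent and identically distributed, with $G(t)=\mathrm{pr}(C_i\ge t)$.

No continuity or overlap condition is imposed. Assumption 2 is needed only when the true weight $G$ is used.

**Proposition 1.** *It suffices to prove Theorems 1 and 2 below when $T_i$ is uniform on $[0,1]$ and $C_i\in[0,1]$. For Theorem 1, one may also assume that $C_i$ takes finitely many values.*

### 2.3 Comparison with existing bounds

Inequality (1.2) is proved under Assumptions 1 and 2. Its ratio to Massart's bound, $1.25e^{C_0\lambda}$, grows without limit in the tail. It also involves $G$, which is usually unknown, so it does not directly give a confidence band. Theorem 1 removes the first limitation and Theorem 2 removes both.

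## 3. Exponential Bound with Known Weights

**Theorem 1.** *Under Assumptions 1 and 2, for all $n\ge1$ and $\varepsilon>0$,*
$$
\mathrm{pr}\Big\{\sup_tG(t)|\hat S(t)-S(t)|>\varepsilon\Big\}\le2e^{-2n\varepsilon^2}.
$$

Theorem 1 contains (1.1) as the case $G\equiv1$. It also shows that $\sup_{t\le t_0}|\hat S(t)-S(t)|$ exceeds $\varepsilon$ with probability at most $2\exp\{-2n\varepsilon^2G(t_0)^2\}$.

The proof follows the state $(Y,y,h)$, where $Y$ is the number at risk, $y=G\hat S$ and $h=GS$. Let $V_-$ be the conditional probability that $h-y$ would later exceed $\varepsilon$ if nobody else were censored. Let $V_+$ be an explicit upper bound for the corresponding probability for $y-h$. We show that censoring does not increase the expectation of $V_-+V_+$ while this sum is below one. The two terms must be treated together, because censoring can increase $V_+$, and the decrease of $V_-$ then compensates. Initially, each term is at most $e^{-2n\varepsilon^2}$.

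## 4. Inference with Estimated Weights

### 4.1 Confidence band

**Theorem 2.** *Under Assumption 1, for all $n\ge1$ and $\varepsilon>0$, almost surely,*
$$
\mathrm{pr}\Big\{\sup_t\hat G(t)|\hat S(t)-S(t)|>\varepsilon\ \Big|\ C_1,\dots,C_n\Big\}\le2e^{-2n\varepsilon^2}.
$$

Thus estimating the weights costs nothing and requires no model for censoring. Staggered entry, clustered dropout and fixed closing dates are all allowed, provided that they are independent of the event times. The band
$$
\hat S(t)\pm\frac1{\hat G(t)}\Big\{\frac{\log(2/\alpha)}{2n}\Big\}^{1/2}
$$
covers $S(t)$ at all times with probability at least $1-\alpha$. It is interpreted as $[0,1]$ where $\hat G(t)=0$. For $\alpha=0.05$ its half-width is about $1.36/\{\sqrt n\,\hat G(t)\}$.

### 4.2 Treatment effects

Consider a trial with arms $r=0,1$ of sizes $n_r$, and put $\varepsilon_r=\{\log(4/\alpha)/(2n_r)\}^{1/2}$.

**Corollary 1.** *If Assumption 1 holds in each arm, then with probability at least $1-\alpha$, for all $t$,*
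$$
\big|\{\hat S_1(t)-\hat S_0(t)\}-\{S_1(t)-S_0(t)\}\big|\le \varepsilon_1/\hat G_1(t)+\varepsilon_0/\hat G_0(t).
$$

Integrating this bound gives intervals for the difference in restricted mean survival time. They hold for all horizons simultaneously, so the horizon may be chosen after seeing the data.

## 5. Examples

**Example 1** (Optimality). Suppose that there is no censoring and $S$ is continuous. At $\varepsilon=\lambda/\sqrt n$, the probabilities in both theorems converge to Kolmogorov's limit $2\sum_{k\ge1}(-1)^{k-1}e^{-2k^2\lambda^2}$. This is asymptotic to $2e^{-2\lambda^2}$ as $\lambda\to\infty$. Hence neither the leading constant nor the exponent can be improved.

**Example 2** (True versus estimated weights). Let $S$ be continuous. Let $C_i=\infty$ with probability $\gamma$, and $C_i=0$ otherwise. With probability $(1-\gamma)^n$ everyone is censored, and then $\sup_tG^{1/2}|\hat S-S|=\gamma^{1/2}$. Taking $\varepsilon<1/2$ and $\gamma$ slightly above $\varepsilon^2$ shows that Theorem 1 fails for the weight $G^{1/2}$, whatever the leading constant. In contrast, conditioning on the number of uncensored patients and applying (1.1) shows that $\hat G^{1/2}$ does satisfy the bound in this example.

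## 6. Discussion

We have shown that Massart's inequality holds for the Kaplan–Meier estimator with either true or estimated weights. The constants are optimal over all censoring distributions. For a particular distribution with heavy censoring, however, our band can be considerably wider than the asymptotic Hall–Wellner band. Example 2 raises the question of whether Theorem 2 holds in general with $\hat G^{1/2}$; our argument does not prove this. Censoring that is independent only given covariates is another natural extension.

---

# Supplementary Material

Section S1 proves Proposition 1, Section S2 gives five lemmas, and Sections S3 and S4 prove the theorems. We assume that $\varepsilon<1$ and $e^{-2n\varepsilon^2}<1/2$, since otherwise both theorems are trivial. In this range, Theorem 1 of Massart (1990) states that the empirical distribution function $F_n$ of $n$ independent uniform variables satisfies
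$$
\mathrm{pr}\big[\sup_{0\le u\le1}\{u-F_n(u)\}>\varepsilon\big]\le e^{-2n\varepsilon^2}. \tag{S.1}
$$

## S1. Proof of Proposition 1

Let $F=1-S$. Realize $T_i=F^{-1}(U_i)$ with independent uniform $U_i$, and put $C_i'=F(C_i)$. Then $T_i\le C_j$ if and only if $U_i\le C_j'$. The sorted sequence of event and censoring labels is therefore unchanged. For the transformed data,
$$
\hat S'\{F(t)\}=\hat S(t),\qquad \hat G'\{F(t)\}\ge\hat G(t),\qquad G'\{F(t)\}\ge G(t),
$$
so neither supremum decreases.

Next replace $C_i'$ by $\lceil kC_i'\rceil/k$, which does not decrease $G'$. Almost surely no $U_i$ equals any $C_j'$, so the Kaplan–Meier curve is unchanged for all large $k$. Fatou's lemma completes the reduction. $\Box$

## S2. Auxiliary lemmas

Place $k$ independent uniform points on $[0,L]$, with counting function $J(\cdot)$, and define
$$
A(k,L,d,w)=\mathrm{pr}\{d-\xi+wJ(\xi)\ge0\text{ for all }\xi\in[0,L]\}.
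$$
This is invariant under common scaling of $(L,d,w)$. It is nondecreasing in $d$ and $w$, and hence nonincreasing in $L$.

We use two classical formulas (Daniels, 1945; Dempster, 1959). For $d>0$ and $L\le d+kw$,
$$
1-A(k,L,d,w)=\sum_{j:\,d+jw<L}\binom kj\frac{d(d+jw)^{j-1}(L-d-jw)^{k-j}}{L^k}, \tag{S.2}
$$
where term $j$ is the probability of first passage below zero at $d+jw$. Also, the polytope
$$
\mathcal P(d,w)=\{0\le\xi_1\le\dots\le\xi_k:\ \xi_i\le d+(i-1)w\text{ for all }i\}
$$
has volume $d(d+kw)^{k-1}/k!$.

**Lemma 1.** *Let $k\ge1$, $0<\ell\le k+1$, $0<\sigma\le1$ and $w\ge1+(1-\sigma)/k$. Then*
$$
A(k,\ell,\sigma,w)\ge\sigma A(k,\ell,1,1),\qquad A(k,\ell,1,1)\ge1/(k+1).
$$

*Proof.* We may take $w=1+(1-\sigma)/k$, so that $\sigma+kw=k+1$. The volume formula gives
$$
A(k,\ell,\sigma,w)=\sigma(k+1)^{k-1}\ell^{-k}\,\mathrm{pr}(\xi_k\le\ell),
$$
where $\xi$ is uniform on $\mathcal P(\sigma,w)\subseteq\mathcal P(1,1)$.

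The set $\mathcal P(1,1)$ is closed under coordinatewise minima and maxima. Its uniform density is thus multivariate totally positive of order two, so decreasing events are positively correlated (Karlin and Rinott, 1980). Both $\{\xi_k\le\ell\}$ and $\mathcal P(\sigma,w)$ are decreasing events in this set. Conditioning on the latter therefore does not reduce the probability of the former, which proves the first claim. The second follows from $A(k,k+1,1,1)=1/(k+1)$. $\Box$

**Lemma 2.** *If $0\le d<L$ and $b=d+k-L\ge0$, then $1-A(k,L,d,1)\ge(1-d/L)^{2b+1}$.*

*Proof.* Reveal the points from left to right. Let $k'$ and $L'$ be the remaining number of points and the remaining length. The height of the process is $b-k'+L'$, and points arrive at rate $k'/L'$. Put $r=2b+1$ and $f=\{(k'-b)_+/L'\}^r$. Until first passage, $0\le f\le1$. At first passage $f=1$, and without passage $f$ ends at zero.

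For $c=k'-b>0$, the drift of $f$ is nonnegative exactly when
$$
(1-1/c)_+^r\ge(c-b-1)/(c+b).
$$
This is trivial for $c\le b+1$. Otherwise it reads $r\,\mathrm{artanh}\{1/(2c-1)\}\le\mathrm{artanh}\{r/(2c-1)\}$, which follows from convexity. Optional stopping proves the claim. $\Box$

In the next two lemmas, $Y\ge2$ is an integer, $a>0$ and $0<m\le Y+a$. Write $N=Y-1$, $z=Y-m$ and $b=a+z$. With $\partial_a$ denoting the right derivative, define
$$
\begin{aligned}
D_1&=Y\{A(N,m,a,Y/N)-A(Y,m,a,1)\}+a\,\partial_aA(Y,m,a,1),\\
D_2&=A(N,m,aY/N,Y/N)-A(Y,m,a,1).
\end{aligned}
$$
These will measure the effect of censoring with known and estimated weights, respectively.

**Lemma 3.** *If $z\le1$, then $D_1\ge0$ and $D_2\ge0$. If also $a+1<m$, then*
$$
D_1\ge\frac{Ya(m-N)}{Nm^2}\Big(1-\frac{a+1}m\Big)^{N-1}. \tag{S.3}
$$

*Proof.* Take $N$ uniform points on $[0,m]$. Let $\pi_j$ be the probability that $a-\xi+J(\xi)$ first passes below zero at $a+j<m$. For each such $j$, write $k=N-j$, $\ell=m-a-j\le k+1$ and $\alpha_j=A(k,\ell,1,1)$. Put $A_0=A(N,m,a,1)$. Conditioning at this passage gives
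$$
\begin{aligned}
A(Y,m,a,1)&=A_0+\sum_j\pi_j\frac{a+j}m\alpha_j,\\
A(N,m,a,Y/N)&=A_0+\sum_j\pi_jA(k,\ell,j/N,Y/N),\\
A(N,m,aY/N,Y/N)&=A_0+\sum_j\pi_jA(k,\ell,(a+j)/N,Y/N).
\end{aligned}
$$
In the first line, the additional point must fall before the passage.

With $Y$ points, first passage at $a+j$ has probability $\pi_jY\ell/\{(k+1)m\}$, by (S.2). Moreover, $A(k+1,\ell,d,1)=d(k+1)\alpha_j/\ell+o(d)$ as $d\downarrow0$, because a point must fall in $[0,d]$. Hence $\partial_aA(Y,m,a,1)=(Y/m)\sum_j\pi_j\alpha_j$.

Set $E_j(r)=A(k,\ell,r/N,Y/N)-r\alpha_j/m$. We have shown that
$$
D_1=Y\sum_j\pi_jE_j(j),\qquad D_2=\sum_j\pi_jE_j(a+j).
$$
For $j\le r\le N$, Lemma 1 gives
$$
E_j(r)\ge r\alpha_j(1/N-1/m)\ge0;
$$
the cases $r=0$ and $k=0$ are immediate. For $N<r<m$, monotonicity gives $E_j(r)\ge(1-r/m)\alpha_j\ge0$. Finally, retain only $j=1$ in $D_1$, and use (S.2) and $\alpha_1\ge1/N$, to obtain (S.3). $\Box$

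**Lemma 4.** *Suppose that $1<z\le a$.*

*(i) If $a^2\ge Y/3$, then $D_2\ge0$.*

*(ii) If $m\le M:=3a^2+5a/2-3/4$, then $D_1\ge0$.*

*Proof.* We compare the sums (S.2) term by term. Let $P_j$ be term $j$ of $1-A(Y,m,a,1)$. Write $x=a+j$, $\ell=m-x>0$ and $K=Y-j=\ell+b$, so that $K\ge3$. The other sums have no additional indices. We use
$$
\log(1+v)\le v-\frac{v^2}{2(1+v)}\quad(v\ge0),\qquad
\log(1-v)\le-v-\frac{v^2}2\quad(0\le v<1). \tag{S.4}
$$

(i) Put $\psi(v)=(v-1)\log(1-1/v)$ and $\mu=Km/(Y\ell)$. The ratio of term $j$ of $1-A(N,m,aY/N,Y/N)$ to $P_j$ is
$$
\mu(1-\mu/K)_+^{K-1}e^{-\psi(Y)}.
$$
Here $\mu-1=(bj+aK)/(Y\ell)\ge a/(K-a)$. By (S.4) and $a>1$, the logarithm of the ratio is at most
$$
\psi(K)-\psi(Y)-\frac{(\mu-1)^2}{2\mu}\le\frac{j}{2(K-1)N}-\frac{a^2}{2K(K-1)},
$$
where we used $-\psi'(v)\le1/\{2(v-1)^2\}$. This is nonpositive for $j=0$. For $j\ge1$ we have $Y\ge4$, and it is nonpositive because $jK\le Y^2/4\le YN/3\le a^2N$.

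(ii) Put $\bar a=a+1$, $t=j/N$ and $\beta=\bar a/x+b/\ell$. Direct calculation gives $a\partial_aP_j=(1-a\beta)P_j$ and $Y\mu=N+x\beta$. Therefore
$$
D_1=\sum_jP_j\big\{N+a\beta-(N+x\beta)(1+t/x)^{j-1}(1-t/\ell)_+^{K-1}\big\}.
$$
The summand vanishes for $j=0$ and is positive for $\ell\le t$. Assume that $j\ge1$ and $\ell>t$. By (S.4),
$$
-\log\{(1+t/x)^{j-1}(1-t/\ell)^{K-1}\}\ge t\Big(\beta-\frac1\ell\Big)+\frac{(K-1)t^2}{2\ell^2}+\frac{(j-1)t^2}{2x(x+t)}.
$$
Apply (S.4) also to $\log\{1+j\beta/(N+a\beta)\}$, and multiply by $2N^2\ell/j$. It then suffices to show that
$$
\frac{N\ell\beta^2}{N+a\beta}\Big(2a+\frac{jN}{N+x\beta}\Big)+\frac{j(K-1)}\ell+\frac{\ell j(j-1)}{x(x+t)}\ge2N. \tag{S.5}
$$

Let $\Lambda=\ell\beta=b+\bar a\ell/x$. If $a\beta(\Lambda-1)\ge N$, the term containing $2a$ alone proves (S.5). Otherwise $N/(N+a\beta)>(\Lambda-1)/\Lambda$. We also have $x\Lambda\le bm\le bN$ and $j(j-1)/\{x(x+t)\}\ge1-2\bar a/x$. So (S.5) follows from
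$$
\Lambda(\Lambda-1)\Big(\frac{2a}\ell+\frac jK\Big)+\frac{j(b-1)}\ell\ge N+b-1+\frac{2\bar a\ell}x. \tag{S.6}
$$

Fix $(a,j,\ell)$ and regard $z\ge1$ as a real variable. Each of $b,N,K,\Lambda$ has slope one in $z$, so the right side of (S.6) has slope 2. Since $\Lambda\le K$, the ratio $\Lambda/K$ is nondecreasing. The left side thus has slope at least $\Lambda x/K\ge\bar am/(\ell+\bar a)\ge\bar a\ge2$. It is enough to prove (S.6) at $z=1$.

At $z=1$, put $\theta=x/m$. Then $\Lambda=\bar a/\theta$, and we define
$$
R=\frac{\bar a(\Lambda-1)}K=\frac{\bar a(\bar a-\theta)}{\theta(1-\theta)m+\theta\bar a}.
$$
Inequality (S.6) is the sum of the two inequalities
$$
\frac{a\Lambda(\Lambda-1)}\ell\ge\frac{2\bar a\ell}x,\qquad
R\Big(m+\frac{a\Lambda}\ell\Big)+\frac{ja}\ell\ge m+a. \tag{S.7}
$$
The first is equivalent to
$$
\frac{a^2}{\theta(1-\theta)^2}+\frac a{\theta(1-\theta)}\ge2m,
$$
whose left side is at least $27a^2/4+4a\ge2M$.

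For the second, we first show that $R\ge1$, or equivalently $m\theta^2-(m+2\bar a)\theta+\bar a^2\ge0$.

- If $m\le2\bar a$, the minimum over $[0,1]$ is $\bar a^2-2\bar a\ge0$.
- If $m>2\bar a$, the original integer $Y=m+z$ is at least 6. Then $6\le M+a$, which forces $a>1.02$. The concave function $4m\bar a^2-(m+2\bar a)^2$ of $m$ is nonnegative at $m=2\bar a$. At $m=M$ it equals $3a^4+7a^3+5a^2/4-29a/4-73/16$, which is positive at $a=1.02$ and increasing thereafter. Hence the discriminant is nonpositive.

If $\ell\le\Lambda+j$, the second inequality in (S.7) follows from $R\ge1$. Otherwise $\theta<1/2$ and $m>3\bar a$. In that case
$$
R\ge\frac{4a^2+6a+2}{M+2\bar a}\ge\frac43,
$$
so $Rm\ge m+a$. $\Box$

**Lemma 5.** *There are $\kappa\in(2,4]$ and $y_0\in[1-1/\kappa,1]$, with $y_0>\varepsilon$, that have the following properties. Put $\eta=\kappa\varepsilon$ and $g(y)=y\log\{1+\eta/(y-\varepsilon)\}$. Then $g$ decreases on $(\varepsilon,y_0]$, increases on $[y_0,1]$, and*
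$$
g(y_0)\ge\log(1+\eta)+2\varepsilon^2. \tag{S.8}
$$

*Proof.* Write $g(y)=y\Gamma_\kappa(\varepsilon/y)$, where $\Gamma_\kappa(s)=\log[\{1+(\kappa-1)s\}/(1-s)]$. Then $g'(y)=\chi_\kappa(\varepsilon/y)$, with $\chi_\kappa(s)=\Gamma_\kappa(s)-s\Gamma_\kappa'(s)$.

For $\kappa>2$, the function $\Gamma_\kappa''$ changes sign once, from negative to positive. Since $\chi_\kappa(0)=0$ and $\chi_\kappa(1-)=-\infty$, the function $\chi_\kappa$ has a unique zero $s_\kappa\in(0,1)$ and is positive before it. Thus $y_0=\min(1,\varepsilon/s_\kappa)$ gives the stated monotonicity. Direct evaluation gives $0.5<s_4<0.51$. We distinguish three cases.

*Case 1: $\varepsilon\le3s_4/4$.* Here $\chi_2(2\varepsilon)<0\le\chi_4(4\varepsilon/3)$. By continuity, some $\kappa\in(2,4]$ has $y_0=1-1/\kappa$. Then $\eta=\varepsilon/(1-y_0)$, and Pinsker's inequality gives
$$
g(y_0)-\log(1+\eta)=y_0\log\frac{y_0}{y_0-\varepsilon}+(1-y_0)\log\frac{1-y_0}{1-y_0+\varepsilon}\ge2\varepsilon^2.
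$$

In the remaining cases take $\kappa=4$, so that $y_0\ge3/4$.

*Case 2: $3s_4/4<\varepsilon\le s_4$.* Convexity of $\Gamma_4$ on $[1/3,1)$ gives $\Gamma_4(s_4)\ge\log5+3.2(s_4-0.5)\ge3.21s_4$. Hence $g(y_0)\ge3.21\varepsilon$. The function $3.21\varepsilon-\log(1+4\varepsilon)-2\varepsilon^2$ is concave on $[0.375,0.51]$ and positive at both endpoints.

*Case 3: $\varepsilon>s_4$.* Here $y_0=1$. The function $f(\varepsilon)=\Gamma_4(\varepsilon)-\log(1+4\varepsilon)-2\varepsilon^2$ satisfies
$$
f'(\varepsilon)=\frac{4\varepsilon(1-3\varepsilon-5\varepsilon^2+12\varepsilon^3)}{(1+3\varepsilon)(1-\varepsilon)(1+4\varepsilon)}.
$$
The cubic increases on $[0.5,1]$ and changes sign in $(0.6,0.61)$, where $f'\ge-0.006$. Since $f(0.6)=\log(35/17)-0.72>0.002$, we conclude that $f>0$ on $[0.5,1)$. $\Box$

## S3. Proof of Theorem 1

*Step 1: The state process.* Make the reductions of Proposition 1. Let $Y$ be the number at risk, $y=G\hat S$ and $h=GS$. The initial state is $(n,1,1)$.

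Between support points of $C_i$ there is no censoring. We call these intervals event phases. During them, $h$ decreases continuously, and each event reduces $Y$ by one and $y$ by $y/Y$. The ratio $y/Y$ stays constant.

At a support point, each patient at risk is retained independently with some probability $\gamma$. If $\gamma=0$, the weight vanishes afterwards and we stop. Otherwise, replace this instant by a censoring phase of artificial duration $-\log\gamma$. In this phase each patient is removed at rate one, and $y$ and $h$ decay exponentially at rate one. Its generator is
$$
\mathcal LV=Y\{V(Y-1,y,h)-V(Y,y,h)\}-(y\partial_y+h\partial_h)V(Y,y,h).
$$
The process cannot leave the strip $|y-h|\le\varepsilon$ during a censoring phase.

*Step 2: Definition of $V$.* For $Y\ge1$ put $m=Yh/y$, $a=Y\varepsilon/y$ and $z=Y-m$. The strip is $|z|\le a$. Define
$$
V_-=1-A(Y,h,\varepsilon,y/Y)=1-A(Y,m,a,1).
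$$
With the notation of Lemma 5, let
$$
\varphi(y)=\exp[-g\{\min(y,y_0)\}/y]\quad(y>\varepsilon),\qquad\varphi(y)=0\quad(y\le\varepsilon).
$$
Put $B=(1+\eta/h)\varphi(y)$, and define
$$
V_+=B^Y\quad(Y\ge2),\qquad V_+=(y-\varepsilon)_+/h\quad(Y=1).
$$
For $y>\varepsilon$ we have $\varphi(y)\ge(y-\varepsilon)/(y-\varepsilon+\eta)$, with equality for $y\le y_0$. Consequently,
$$
B\ge(y-\varepsilon)_+/h\quad\text{whenever }y-h\le\varepsilon. \tag{S.9}
$$

In the strip, set $V=V_-+V_+$ for $Y\ge1$ and $V=1(y>\varepsilon)$ for $Y=0$. Outside it, set $V=1$. By (S.9), $V\ge1$ when $y-h=\varepsilon$ and $Y\ge1$. A state in the strip with $Y=0$ and $y\le\varepsilon$ never leaves the strip.

Stop the process when $V$ first reaches or exceeds one. By (S.1), (S.8) and (S.9), $V(n,1,1)\le2e^{-2n\varepsilon^2}$. The theorem follows by optional stopping once we show that the stopped $V$ is a supermartingale.

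*Step 3: Event phases.* Without further censoring, the values of $h$ at the remaining event times are independent and uniform on $[0,h]$. Thus $V_-$ is the conditional probability of a later exit through $h-y>\varepsilon$, and it is a martingale up to that exit.

At a later level $h'$, the number at risk is binomial with parameters $Y$ and $h'/h$. Hence $(1+\eta/h)^Y$ is a martingale. The factor $\varphi(y)^Y$ is nonincreasing, because $Y/y$ is constant and $y\log\varphi(y)$ is nondecreasing in $y$. When $Y$ reaches one, the change of formula does not increase $V_+$, by (S.9). Afterwards $V_+$, taken as zero after the last event, is a martingale. This proves the required property in event phases.

The argument for $V_+$ remains valid after a lower exit. So $V_+$ bounds the probability of an upper exit without further censoring. Reflecting the uniform points expresses this as
$$
V_+\ge1-A(Y,m,a-z,1). \tag{S.10}
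$$

*Step 4: Censoring and $V_-$.* Between removals, $V$ is continuous and piecewise continuously differentiable along the flow. It suffices to prove $\mathcal LV\le0$ at states with $V<1$.

For $Y=1$ we have $V=(1-\varepsilon/h)_++(y-\varepsilon)_+/h$, and
$$
\mathcal LV=(1-y/h)\,1(y>\varepsilon)-1(h>\varepsilon)\le0.
$$

Let $Y\ge2$. Along the flow, $m$ is constant and $a$ grows at rate $a$, so $\mathcal LV_-=-D_1$. If $z\le1$, Lemma 3 gives $D_1\ge0$. If $m\le a$, then $D_1=0$. In the remaining case $1<z\le a<m$, Lemma 2 and (S.10) give
$$
1>V\ge\Big(1-\frac am\Big)^{2(a+z)+1}+\Big(1-\frac{a-z}m\Big)^{2a+1}\ge2\exp\Big\{-\frac{4a^2+2a-z}{2(m-a)}\Big\}.
$$
The last step uses the arithmetic–geometric mean inequality and $-\log(1-d/m)\le d/(m-a)$ for $0\le d\le a$. Since $\log4>4/3$ and $z>1$, it follows that $m<M$. Lemma 4(ii) now gives $D_1\ge0$.

*Step 5: Censoring and $V_+$.* It remains to show that $\mathcal LV_+\le D_1$ for $Y\ge2$. We may assume that $y>\varepsilon$. Write $N=Y-1$, $s=\varepsilon/y<1$ and $\rho=y/h$. Then
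$$
\mathcal L(B^Y)=YB^N\nu,\qquad\nu=1-\varphi-(1+\eta/h)y\varphi'.
$$
For $y\le y_0$, put $\omega=\kappa s/\{1+(\kappa-1)s\}\le4s/(1+3s)\le1$. Direct calculation gives
$$
\nu=\omega^2(1-1/\kappa-\rho),\qquad B=(1-s)\{1-\omega(1-1/\kappa-\rho)\}. \tag{S.11}
$$

For $y>y_0$, put $c=g(y_0)$. The condition $\nu\le0$ reads $(e^{c/y}-1)y/c\le1+\eta/h$. It holds at $(y,h)=(y_0,1)$ by (S.11), since $\varphi$ is continuously differentiable there and $y_0\ge1-1/\kappa$. By monotonicity it holds for all $y>y_0$ and $h\le1$.

If $\nu\le0$ we are done, using (S.9) when $Y=2$. Suppose that $\nu>0$. Then (S.11) applies, $\rho<3/4$, and
$$
\nu\le\frac{16s^2}{(1+3s)^2}\Big(\frac34-\rho\Big),\qquad(1-s)\Big(\rho+\frac14\Big)\le B\le1-s. \tag{S.12}
$$
For $Y=2$, this gives
$$
\mathcal LV_+=2\{\rho(1-s)-B(1-\nu)\}\le2(1-s)\{\rho-(\rho+1/4)^2\}\le0.
$$

For $Y\ge3$, put $\delta=1-\rho$. We have $z<0$ and $(a+1)/m=\rho(s+1/Y)<1$, so (S.3) applies. By (S.3) and (S.12), it suffices to prove that
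$$
\frac{\rho(\delta N+1)}{NY}\Big(\frac{1-\rho s-\rho/Y}{1-s}\Big)^{N-1}\ge\Big(\delta-\frac14\Big)\frac{16s(1-s)}{(1+3s)^2}. \tag{S.13}
$$
In the strip, $s\ge u:=\delta/\rho>1/3$. The left side is nondecreasing in $s$, because $\rho(1+1/Y)\le1$. The right side decreases for $s\ge1/5$. We may therefore take $s=u$.

At $s=u$, the left side of (S.13) equals
$$
(1-u)\frac{\delta N+1}{N^2}\Big(\frac NY\Big)^N(1-u^2)^{-N}
\ge(1-u)\frac{(\delta N+1)e^{Nu^2}}{eN^2}\ge(1-u)\Big(\delta u^2+\frac23u^4\Big).
$$
Here we used $e^v\ge ev$ and $e^v\ge e^2v^2/4$ for $v\ge0$. The right side is at most $(4/3)(1-u)(\delta-1/4)$, since $(1+3u)^2\ge12u$. Substituting $\delta=u/(1+u)$ reduces the claim to
$$
2u^5+2u^4+3u^3-3u+1\ge0\qquad(0\le u\le1).
$$
This polynomial is convex on $[0,1]$. At $u=0.45$ its value exceeds $0.04$ and its derivative has absolute value below $0.04$. Its tangent there is thus positive on $[0,1]$, which proves (S.13) and the theorem. $\Box$

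## S4. Proofs of Theorem 2 and Corollary 1

Make the reduction of Proposition 1 and condition on the censoring times. Process simultaneous censorings one at a time. Put $y=\hat G\hat S$ and $h=\hat GS$, with the products taken over the observations processed so far. Then $y=Y/n$, so $m=nh$ and $a=n\varepsilon$. Since $n\varepsilon^2>(\log2)/2>1/3$, we always have $a^2\ge Y/3$.

In the strip $|y-h|\le\varepsilon$, define
$$
V=1-A(Y,m,a,1)+(1+\eta/h)^Ye^{-ng(y_0)}\qquad(Y\ge1),
$$
and $V=0$ for $Y=0$. Set $V=1$ outside the strip. On the boundary $y-h=\varepsilon$, the last term equals $e^{n\{g(y)-g(y_0)\}}\ge1$. As in Step 3 above, $V$, stopped when it first reaches or exceeds one, is a supermartingale between censorings.

If $Y=1$, a censoring makes both the weight and $V$ zero. If $Y\ge2$, it maps $(Y,y,h)$ to $(N,yN/Y,hN/Y)$, which remains in the strip. The event times of the remaining patients are still conditionally independent and uniform.

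By scale invariance, the first part of $V$ changes by $-D_2$. This is nonpositive by Lemmas 3 and 4(i). The second part does not increase, because $(1+v/N)^N\le(1+v/Y)^Y$ for $v=Y\eta/h$.

The stopped $V$ is therefore a nonnegative supermartingale. Its initial value is at most $2e^{-2n\varepsilon^2}$, by (S.1) and (S.8). Optional stopping proves Theorem 2.

Corollary 1 follows by applying Theorem 2 to each arm with error probability $\alpha/2$, and then using the triangle inequality. $\Box$
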